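\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theostar}{Theorem}
\numberwithin{equation}{section}

\title[Complexity of arithmetic orbifolds]{Topological complexity of arithmetic locally symmetric orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

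\begin{document}

\begin{abstract}
We show that every arithmetic locally symmetric orbifold has, after truncation of its cusps, a triangulation of size linear in the volume, in which the degree of a vertex is bounded in terms of its own isotropy group. Moreover the orbifold, and the classifying space of the lattice up to any given dimension, have the homotopy type of bounded degree complexes of linear size. This extends Fr\k{a}czyk, Hurtado and Raimbault's solution of Gelander's conjecture to lattices with torsion, in every rank. It gives linear bounds on the logarithm of the torsion in the homology of all arithmetic lattices.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Topological complexity of orbifolds}
Let $X$ be an $n$-dimensional symmetric space of non-compact type, let $\Gamma$ be a lattice in $G=\Isom(X)$ and put $M=\Gamma\bs X$. Gelander conjectured that if $\Gamma$ is arithmetic and torsion-free, then $M$ has the homotopy type of a simplicial complex with $O(\vol M)$ simplices and bounded vertex degrees. He treated the non-compact case in \cite{Gelander1}. The compact case was proved by Fr\k{a}czyk \cite{Fraczyk} in dimensions $2$ and $3$, and by Fr\k{a}czyk, Hurtado and Raimbault \cite[Theorem 1]{FHR} in general.

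Many of the most natural arithmetic lattices have torsion. One cannot simply pass to a manifold cover, because the least index of a torsion-free subgroup is unbounded \cite{GS}, and much less is known for them. Samet \cite{Samet} bounded the rational Betti numbers of orbifolds linearly in the volume. Kapon and Slutsky \cite{KS} did so over all fields in negative curvature, leaving non-positive curvature open. Torsion in homology was bounded by Emery \cite{Emery} for non-uniform arithmetic lattices, away from small primes, and by Senska \cite{Senska} for hyperbolic orbifolds, with constants depending on the orders of the finite subgroups.

One may also ask for a homeomorphism in place of a homotopy equivalence. For closed manifolds an approach through Delaunay triangulations is indicated in \cite[Section 6.1]{FHR}. Alpert and Belolipetsky \cite{AB} triangulated closed arithmetic hyperbolic $3$-orbifolds with $O_\delta(\vol(M)^{1+\delta})$ simplices, for every $\delta>0$.

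We treat both questions for all arithmetic lattices. They may have torsion, and they need not be uniform or irreducible. Call a triangulation of an orbifold \emph{compatible} if the isotropy group is constant along each open simplex, and write $\Gamma_v$ for the isotropy group of a point $v$.

\begin{theostar}\label{thm-tri}
There are constants $A,B$, depending only on $X$, with the following property. For every arithmetic lattice $\Gamma\subset G$, the orbifold $M=\Gamma\bs X$ is diffeomorphic to the interior of a compact orbifold with boundary $M_0$, equal to $M$ if $M$ is compact, which has a compatible triangulation such that
\begin{enumerate}
\item there are at most $A\vol(M)$ simplices;
\item each vertex $v$ lies in at most $B\,|\Gamma_v|^{n(n+1)}$ simplices.
\end{enumerate}
\end{theostar}

In particular the degree is bounded at every non-singular vertex. For torsion-free $\Gamma$ we recover the theorems of \cite{Gelander1} and \cite{FHR}, with a triangulation in place of a homotopy equivalence.

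The bound in (1) has the right order for every compact $M$. The dependence on $\Gamma_v$ in (2) cannot be removed, whatever the number of simplices (Proposition \ref{prop-sharp}). Up to homotopy, however, it disappears, and Gelander's conjecture holds for arithmetic orbifolds without change. In the presence of torsion $M$ is not a classifying space for $\Gamma$, so there are two statements to prove.

\begin{theostar}\label{thm-hom}
Let $\Gamma\subset G$ be an arithmetic lattice and $M=\Gamma\bs X$.
\begin{enumerate}
\item The space $M$ is homotopy equivalent to a simplicial complex with at most $A\vol(M)$ simplices, each vertex of which lies in at most $B$ simplices. Here $A,B$ depend only on $X$.
\item For every $j\ge1$ there is a connected simplicial complex $K_j$ with $\pi_1(K_j)\cong\Gamma$ and $\pi_i(K_j)=0$ for $2\le i\le j$, which satisfies the same bounds with constants depending only on $X$ and $j$.
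\end{enumerate}
\end{theostar}

Taking $j=1$ gives a presentation of $\Gamma$ of total length $O(\vol M)$. We also obtain the following bounds on homology, with no exceptional primes.

\begin{theostar}\label{thm-tors}
For every $i\ge0$ there is $C=C(X,i)$ such that every arithmetic lattice $\Gamma\subset G$ satisfies
\[
\log|H_i(M,\ZZ)_{\rm tors}|+\log|H_i(\Gamma,\ZZ)_{\rm tors}|\le C\vol(M).
\]
The $i$-th Betti numbers of $M$ and of $\Gamma$ over any field are at most $C\vol(M)$.
\end{theostar}

By Margulis' arithmeticity theorem, these results apply to all irreducible lattices when $X$ has rank at least two.

\subsection{Triangulations of polynomial local complexity}
We measure how thin $M$ is at a point by the function
\[
N_R(x)=|\{\gamma\in\Gamma: d(x,\gamma x)\le R\}|.
\]
Unlike the inverse of the injectivity radius, it stays finite on the singular set. The main new ingredient is a triangulation whose local size is polynomial in this function. Its construction does not use arithmeticity.

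\begin{theostar}\label{thm-gen}
For every uniform lattice $\Gamma\subset G$, the orbifold $M$ has a compatible triangulation satisfying Theorem \ref{thm-tri}(2), with at most
\[
A\int_M N_6(x)^{n(n+1)+1}\,dx
\]
simplices, where $A$ depends only on $X$.
\end{theostar}

The arithmetic input comes from \cite{FHR} and rests on Breuillard's height gap theorem \cite{Breuillard}. It says that $N_R$ is at most polynomial in the degree of the trace field, while the set where $N_R>1$ has exponentially small relative volume. So all moments of $N_R$ are bounded, and any construction of polynomial local cost has linear total cost. We use this first to triangulate, and then to reduce the degrees.

\subsection*{Remarks}
Several of our tools have antecedents. Nets of variable scale are used in \cite{Fraczyk,FHR}, and covers adapted to the singular strata in \cite{Samet}. Weighted Voronoi cells in which balls protect the lower strata come from mesh generation \cite{CDR}, as does the use of the local lemma to reach general position \cite{BDG}. The function with which we truncate the cusps is of the kind used in \cite{BGS,Gelander2}.

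Some hypothesis on $\Gamma$ is needed. Dehn fillings in $\HH^3$ violate Theorem \ref{thm-hom}(1), and triangle groups in $\HH^2$ violate Theorem \ref{thm-hom}(2). We do not prove linear bounds for non-arithmetic lattices, and we have not tried to optimise the exponent $n(n+1)$.

\section{Preliminaries on arithmetic lattices}

\subsection{Arithmetic lattices}
We give $X$ the metric defined by the Killing form of the Lie algebra $\g$ of $G$. Any other symmetric metric has proportional volume and no additional isometries. Then $G=\operatorname{Aut}(\g)$, and its identity component $G^\circ$ has finite index. Unless stated otherwise, $C$ and $c$ denote positive constants depending only on $X$, which may change from line to line.

We often use the inequality $N_R(y)\le N_{R+2d(x,y)}(x)$. By \emph{packing} we mean the fact that, for $r\le R\le 5$, an $r$-separated subset of a ball of radius $R$ in $X$ or in $M$ has at most $C(R/r)^n$ points.

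Let $\Gamma\subset G$ be a lattice. There is a decomposition $G^\circ=\prod_iG_i$, unique up to order, such that the projections $\Gamma_i\subset G_i$ of $\Gamma\cap G^\circ$ are irreducible lattices \cite[Theorem 5.22]{Rag}. The lattice $\Lambda=\prod_i\Gamma_i$ is normalised by $\Gamma$ and contains $\Gamma\cap G^\circ$ with finite index. We write $X=\prod_i X_i$ accordingly.

The lattice $\Gamma$ is \emph{arithmetic} if every $\Gamma_i$ is. This means that there are a number field $k_i$, the trace field, and an absolutely simple adjoint $k_i$-group $\mathbf G_i$, such that $\mathbf G_i(k_i\otimes\RR)^\circ$ is the product of $G_i$ with a compact group and $\Gamma_i$ is the projection of an arithmetic subgroup of $\mathbf G_i(k_i)$. In particular $\Gamma_i$ preserves a $\ZZ$-lattice in the Lie algebra of $\mathbf G_i(k_i\otimes\RR)$. If $\Gamma_i$ is uniform, it has no non-trivial unipotent element. If it is not, then $\mathbf G_i$ is isotropic, so there is no compact factor and $[k_i:\QQ]\le\dim\g$.

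A point $x\in X$, with Cartan involution $\theta_x$, defines a norm on $\g$ by $\|Y\|_x^2=-\operatorname{tr}(\operatorname{ad}Y\operatorname{ad}\theta_xY)$. We have $\|Y\|_y\le e^{d(x,y)}\|Y\|_x$ and $d(x,\exp(Y)x)\le\|Y\|_x$. Let $\cU$ be the set of non-zero nilpotent $Y\in\g$ with $\exp Y\in\Lambda$. It is $\Gamma$-invariant and meets every bounded subset of $\g$ in a finite set. For $a>0$ put
\[
X^a=\{x\in X:\|Y\|_x\ge a\text{ for all }Y\in\cU\}.
\]

\subsection{Moments of $N_R$}
We use the following result, which allows torsion.

\begin{theorem}[{\cite[Proposition 5.1 and Theorem 4]{FHR}}]\label{thm-FHR}
There are $\alpha,m,D_0>0$, depending only on $X$, such that every uniform irreducible arithmetic lattice $\Gamma\subset G^\circ$ whose trace field has degree $D\ge D_0$ satisfies
\[
\sup_X N_{\alpha D}\le D^m,\qquad
\vol\{x\in M:N_{\alpha D}(x)>1\}\le e^{-\alpha D}\vol(M).
\]
\end{theorem}

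\begin{proposition}\label{prop-mom}
Let $a>0$ and $R,p\ge1$. There is $C'=C'(X,a,R,p)$ such that the following hold for every arithmetic lattice $\Gamma\subset G$.
\begin{enumerate}
\item The function $N_R$ is bounded on $X^a$, by a number that may depend on $\Gamma$, and $\int_{\Gamma\bs X^a}N_R^p\le C'\vol(M)$.
\item If $x\in X^a$, at most $C'$ elements $Y\in\cU$ have $\|Y\|_x\le1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $N^i(x)$ count the elements of $\Gamma_i$ moving $x$ by at most $2R$. If $\gamma,\gamma'\in\Gamma$ lie in the same component of $G$ and move $x$ by at most $R$, then $\gamma^{-1}\gamma'\in\Lambda$ moves $x$ by at most $2R$. Hence $N_R\le[G:G^\circ]\prod_iN^i$.

Choose $\alpha,m,D_0$ valid for all factors of $X$. Call $i$ \emph{large} if $D_i=[k_i:\QQ]$ exceeds $\max(D_0,2R/\alpha,\dim\g)$. In that case $\Gamma_i$ is uniform. By Theorem \ref{thm-FHR}, $N^i$ is bounded and the mean of $(N^i)^p$ over $\Gamma_i\bs X_i$ is at most $1+D_i^{mp}e^{-\alpha D_i}$. This is bounded independently of $D_i$.

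Suppose $i$ is not large. Fix $o\in X$ and write $x=go\in X^a$ with $g\in G^\circ$. Let $\gamma\in\Gamma_i$ be such that $g^{-1}\gamma g$ lies in a fixed compact neighbourhood $\Omega$ of the identity. Its characteristic polynomial on the Lie algebra of $\mathbf G_i(k_i\otimes\RR)$ is monic and integral, with bounded degree and bounded roots. So the eigenvalues of $\gamma$ lie in a fixed finite set. After shrinking $\Omega$, the only possible eigenvalue on $\g$ is $1$, so $\gamma=\exp Y$ with $Y$ nilpotent. After shrinking it again we have $\|Y\|_x<a$, and therefore $\gamma=1$. The final $\Omega$ depends only on $X,a,R$. Since $\{h\in G:d(o,ho)\le2R\}$ is compact, $N^i$ is bounded on $X^a$ in terms of $X,a,R$.

Thus on $X^a$ the function $N_R^p$ is at most a constant times $\Psi=\prod_{i\text{ large}}(N^i)^p$. The function $\Psi$ is invariant under the lattice $\Gamma\Lambda$. Its mean over $\Gamma\bs X$ therefore equals its mean over $\Lambda\bs X=\prod_i\Gamma_i\bs X_i$, which is bounded. This proves (1).

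In (2), the elements $\exp Y$ are distinct, move $x$ by at most $1$, and have trivial components in the large factors. Their number is at most the product of the remaining $N^i(x)$.
\end{proof}

\subsection{Truncating the cusps}

\begin{proposition}\label{prop-cusp}
For every arithmetic lattice $\Gamma\subset G$ there is a smooth $\Gamma$-invariant function $f_\infty$ on $X$, equal to $1$ if $\Gamma$ is uniform, such that $X_0=\{f_\infty\ge0\}$ has the following properties.
\begin{enumerate}
\item The quotient $M_0=\Gamma\bs X_0$ is compact. The space $X$ is equivariantly diffeomorphic to the interior of $X_0$, and equivariantly deformation retracts onto $X_0$.
\item We have $|df_\infty|\ge c$ wherever $|f_\infty|\le1/2$. On the $1$-neighbourhood of $X_0$, the derivatives of $f_\infty$ of order $k$ are bounded in terms of $X$ and $k$.
\item We have $X_0\subset X^\eps$, where $\eps>0$ depends only on $X$.
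\end{enumerate}
\end{proposition}

\begin{proof}
By the Zassenhaus--Kazhdan--Margulis theorem \cite[Theorem 8.16]{Rag}, $G$ has a neighbourhood of the identity whose intersection with any discrete subgroup lies in a connected nilpotent subgroup. Hence there is $\eps\in(0,1/2]$ such that, for each $x$, the elements $\exp Y$ with $Y\in\cU$ and $\|Y\|_x\le2\eps$ lie in a connected nilpotent subgroup. By Lie's theorem they generate a unipotent group. Such a group lies in the unipotent radical of a minimal parabolic subgroup \cite[\S8]{BT}.

So there is an Iwasawa decomposition $\g=\mathfrak k\oplus\mathfrak a\oplus\mathfrak n$, adapted to $\theta_x$, with all these $Y$ in $\mathfrak n$. Choose a unit vector $H\in\mathfrak a$ with $\chi(H)\ge c$ for all positive roots $\chi$. Along the geodesic $x_\tau=\exp(\tau H)x$ we have $\|Y\|_{x_\tau}^2=\sum_\chi e^{-2\tau\chi(H)}\|Y_\chi\|_x^2$. Therefore
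\begin{equation}\label{eq-decr}
\frac{d}{d\tau}\Big|_{\tau=0}\log\|Y\|_{x_\tau}\le-c
\qquad(Y\in\cU,\ \|Y\|_x\le2\eps).
\end{equation}

Fix a smooth function $\varphi\colon(0,\infty)\to[0,\infty)$ which vanishes on $[2\eps,\infty)$, has negative derivative on $(0,2\eps)$, tends to infinity at $0$ and satisfies $\varphi(\eps)=2$. Put
\[
\Phi(x)=\sum_{Y\in\cU}\varphi(\|Y\|_x),\qquad f_\infty=1-\Phi.
\]
The sum is locally finite, and (3) is clear.

Each sublevel set of $\Phi$ lies in some $X^a$, on which $N_1$ is bounded. The balls of radius $1/2$ in $M$ centred in its image thus have volume bounded below. Since $M$ has finite volume, this image is compact. By \eqref{eq-decr}, $\Phi$ has no critical point where it is positive. The flow of $\nabla\Phi/|\nabla\Phi|^2$ therefore identifies $\{\Phi>0\}$ equivariantly with $\{\Phi=1\}\times(0,\infty)$, the second coordinate being $\Phi$. This gives (1).

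On $X^{\eps/e}$ the number of non-zero terms of $\Phi$ is at most $C$, by Proposition \ref{prop-mom}(2). By homogeneity each term has bounded derivatives there. This set contains the $1$-neighbourhood of $X_0$. Finally, if $1/2\le\Phi(x)\le3/2$, then $x\in X^\eps$ and some term is at least $1/(2C)$. For this term $\|Y\|_x$ lies in a fixed compact subinterval of $(0,2\eps)$, so \eqref{eq-decr} gives $|d\Phi|\ge c$.
\end{proof}

\section{Triangulations}

In this section $\Gamma$ is either an arithmetic lattice, with $f_\infty$ as in Proposition \ref{prop-cusp}, or an arbitrary uniform lattice, with $f_\infty=1$ and $X_0=X$. Our aim is the following statement.

\begin{proposition}\label{prop-tri}
There is a $\Gamma$-invariant triangulation $\widetilde T$ of $X_0$, whose quotient $T$ is a compatible triangulation of $M_0$, with the following properties.
\begin{enumerate}
\item Simplices have diameter at most $1$. Each vertex has a $\Gamma$-invariant type in $\{0,\dots,n\}$, and adjacent vertices have different types.
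\item At most $CN_5(x)^{n(n+1)}$ simplices meet any ball $B(x,1)$.
\item Each vertex $v$ lies in at most $C|\Gamma_v|^{n(n+1)}$ simplices.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm-tri} and \ref{thm-gen}]
Let $\cA\subset X_0$ consist of one lift of each point of a maximal $1$-separated subset of $M_0$, for the metric of $M$. The balls $B(a,1/2)$, $a\in\cA$, have disjoint images in $M$, of volume at least $c/N_1(a)$. On $B(a,1/2)$ we have $N_6\ge N_5(a)$. So for every $p\ge1$,
\[
\sum_{a\in\cA}N_5(a)^p\le C\int_{M_1}N_6^{p+1},
\]
where $M_1$ is the $1$-neighbourhood of $M_0$. Every simplex of $T$ has a lift meeting some $B(a,1)$. Theorem \ref{thm-gen} follows by taking $p=n(n+1)$.

If $\Gamma$ is arithmetic then $M_1\subset\Gamma\bs X^{\eps/e}$, and Proposition \ref{prop-mom} gives
\begin{equation}\label{eq-sum}
\sum_{a\in\cA}N_5(a)^p\le C(X,p)\vol(M).
\end{equation}
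Together with Proposition \ref{prop-cusp}(1), this proves Theorem \ref{thm-tri}.
\end{proof}

To prove Proposition \ref{prop-tri} we cover $X$ by balls, starting with the singular strata of smallest dimension and using much smaller balls at each new stage. We then adjust the radii so that the balls cut out nearly convex cells.

\subsection{The centres}
Put $\kappa=2(n+3)$ and let $0<\lambda\le1/(1000\kappa)$. We will fix $\lambda$, in terms of $X$ only, in Lemma \ref{lem-convex}. \emph{Until then, the constants $C,c$ do not depend on $\lambda$.}

For $x\in X$, the fixed set $\Fix(\Gamma_x)$ is a connected, complete, totally geodesic submanifold. Its dimension is the \emph{level} $\lev(x)$. Put
\[
r(x)=\min\bigl(1,\min_{\gamma\notin\Gamma_x}d(x,\gamma x)\bigr),
\qquad R(x)=\lambda^{\lev(x)+1}r(x).
\]
Suppose that $d(x,y)<r(x)/2$. An element fixing $y$ moves $x$ by less than $r(x)$, so it fixes $x$. Hence
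\begin{equation}\label{eq-near}
\begin{gathered}
\Gamma_y\subset\Gamma_x\text{ and }\lev(y)\ge\lev(x);\\
\text{if the levels agree, }\Gamma_y=\Gamma_x\text{ and }|r(x)-r(y)|\le2d(x,y).
\end{gathered}
\end{equation}

We choose sets $S_0,\dots,S_n$ of \emph{centres} in turn. Consider the points $x$ of level $j$ such that $d(x,s)\ge(j+1)R(s)$ for all centres $s$ of smaller level. Among them, let $S_j$ be a maximal $\Gamma$-invariant set whose distinct points satisfy $d(s,s')\ge\min(R(s),R(s'))$. A single orbit always satisfies this condition. By maximality,
\begin{equation}\label{eq-cover}
\begin{gathered}
\text{every point $x$ has }d(x,s)<(\lev(x)+1)R(s)\\
\text{for some centre $s$ with }\lev(s)\le\lev(x).
\end{gathered}
\end{equation}

The function $r$ is not bounded below near a singular point. At the centres, however, it is at worst polynomially small.

\begin{lemma}\label{lem-scale}
Let $x\in X$ and $0<\rho\le1$, and let $N$ be the number of $\gamma\in\Gamma$ with $d(x,\gamma x)<\rho$. Every centre $t$ with $d(x,t)\le\rho/8$ satisfies
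\[
r(t)>\frac{\rho}{16}\,Q^{-(n+1)},\qquad\text{where }Q=N\lambda^{-(n+1)}.
\]
\end{lemma}

\begin{proof}
First let $t$ be any centre with $d(x,t)\le\rho/4$ and $Nr(t)<\rho/2$. We claim that there is a centre $t'$ with
\begin{equation}\label{eq-step}
\lev(t')<\lev(t),\qquad r(t')\le Qr(t),\qquad d(t,t')\le Qr(t).
\end{equation}
Since $r(t)<1$, some $\gamma$ has $d(t,\gamma t)=r(t)$. Put $\Sigma=\Gamma_t\cup\{\gamma^{\pm1}\}$. Elements of $\Sigma^N$ move $t$ by at most $Nr(t)$, so they move $x$ by less than $\rho$. Thus $|\Sigma^N|\le N$, and the chain $\Sigma^0\subset\Sigma^1\subset\dots\subset\Sigma^N$ is not strictly increasing. It follows that $\Sigma^N$ is a finite group.

This group fixes the circumcentre $y$ of the orbit $\Sigma^Nt$, and $d(t,y)\le Nr(t)$. The set $\Fix(\Gamma_y)$ is contained in $\Fix(\Gamma_t)$ and does not contain $t$. So $\lev(y)<\lev(t)$. Let $t'$ be a centre given by \eqref{eq-cover} for $y$. Then
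\[
d(y,t')<(\lev(y)+1)R(t'),\qquad d(t,t')\ge(\lev(t)+1)R(t').
\]
Hence $R(t')\le d(t,y)\le Nr(t)$ and $d(t,t')\le(n+1)Nr(t)$. This proves \eqref{eq-step}.

Now suppose that $t_0$ contradicts the lemma, and apply \eqref{eq-step} repeatedly. After $k\le n$ steps we have $r(t_k)\le Q^kr(t_0)$ and $d(t_0,t_k)\le2Q^kr(t_0)$. So $Nr(t_k)\le\rho/16$ and $d(x,t_k)\le\rho/4$, and another step is possible. We obtain $n+2$ centres of strictly decreasing levels, which is absurd.
\end{proof}

In particular the set of centres is locally finite. We now discard the centres $s$ for which $B(s,(n+3)R(s))$ misses $X_0$. Finitely many orbits remain, and \eqref{eq-cover} still holds for $x\in X_0$.

Let $D_s$ be the closed ball of radius $\kappa R(s)$ about $s$. We treat the symbol $\infty$ as an additional $\Gamma$-fixed index, with $\lev(\infty)=-1$ and $R(\infty)=1$. For a centre $s$ put
\[
\cN(s)=\{\infty\}\cup\{\text{centres }t:\ \lev(t)\le\lev(s),\ D_t\cap D_s\ne\emptyset\}.
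\]

\begin{lemma}\label{lem-nbr}
Let $t\in\cN(s)$. Then $\Gamma_s$ fixes $t$. If $\lev(t)=\lev(s)$ then $1/2\le R(s)/R(t)\le2$, and otherwise $R(s)/R(t)\le\lambda$. If $t\neq\infty$ then $d(s,t)\le3\kappa R(t)$. Moreover $|\cN(s)|\le C$, and distinct elements of $\cN(s)$ lie in distinct orbits.
\end{lemma}

\begin{proof}
We may assume $t\ne\infty$. Then $d(s,t)\le\max(r(s),r(t))/500$, so \eqref{eq-near} applies at whichever point has the larger value of $r$. If the levels agree, we get $\Gamma_s=\Gamma_t$ and the bound on the ratio. If $\lev(t)<\lev(s)$, we get $r(s)<r(t)$ and $\Gamma_s\subset\Gamma_t$. In both cases the bound on $d(s,t)$ follows.

Two centres $t,t'\in\cN(s)$ of the same level thus satisfy $d(t,t')\le\max(r(t),r(t'))/100$. If they are distinct, they lie in distinct orbits by the definition of $r$. By \eqref{eq-near}, $R(t)$ and $R(t')$ agree up to a factor $2$. Packing now bounds the number of elements of each level.
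\end{proof}

\subsection{General position}
Give each centre a weight $w_s\in[(n+2)^2,(n+3)^2]$, constant on orbits, and put
\[
f_s(x)=d(x,s)^2-w_sR(s)^2.
\]
To a centre $s$ we attach two families of $\Gamma_s$-invariant functions, indexed by $t\in\cN(s)$:
\[
g_{s,t}=\frac{f_t}{R(s)R(t)},\qquad
h_{s,t}=\begin{cases}
g_{s,t}&\text{if }\lev(t)<\lev(s),\\
(f_t-f_s)/R(s)^2&\text{if }\lev(t)=\lev(s),\ t\ne s,\\
-g_{s,s}&\text{if }t=s.
\end{cases}
\]

We read them in the chart $u\mapsto\exp_s(R(s)u)$, $|u|\le2\kappa$, in which $\Gamma_s$ acts linearly. The image of this chart lies in the $1$-neighbourhood of $X_0$. On it $|df_t|\le CR(t)$, and the derivatives of $f_t$ of order $k$ are bounded in terms of $X$ and $k$. By Lemma \ref{lem-nbr}, for every $k\ge1$ the $u$-derivatives of order $k$ of $g_{s,t}$ and $h_{s,t}$ are bounded in terms of $X$ and $k$. Furthermore,
\begin{equation}\label{eq-flat}
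h_{s,s}=w_s-|u|^2,\qquad \|\partial_u^2h_{s,t}\|\le C\lambda\quad(t\ne s).
\end{equation}
Indeed, if $t$ has smaller level, the second derivatives are at most $CR(s)/R(t)$. If it has the same level, they are the second derivatives of $d(\cdot,t)^2-d(\cdot,s)^2$ in normal coordinates at $s$, which are at most $Cd(s,t)$.

Call a family of functions on $D_s$ \emph{$\eta$-transverse} if, for every non-empty subfamily $\phi_1,\dots,\phi_k$ and every $x\in D_s$,
\[
\max_i|\phi_i(x)|<\eta\quad\Longrightarrow\quad
R(s)^k\,|d\phi_1\wedge\dots\wedge d\phi_k|_x\ge\eta.
\]
The norm is the Riemannian one. With the factor $R(s)^k$ it is uniformly comparable to the Euclidean norm in the chart.

\begin{lemma}\label{lem-gp}
There is $\eta>0$, depending on $X$ but not on $\lambda$ or $\Gamma$, and a choice of weights for which both $(g_{s,t})_t$ and $(h_{s,t})_t$ are $\eta$-transverse for every centre $s$.
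\end{lemma}

\begin{proof}
We proceed level by level, with constants $\eta_{-1}\ge\eta_0\ge\dots\ge\eta_n=\eta$. Let $\eta_{-1}=\min(1/2,c)$, with $c$ as in Proposition \ref{prop-cusp}(2). Assume that the weights of level less than $j$ have been chosen, and that the conclusion holds in these levels with $\eta_{j-1}$. Let $s$ have level $j$.

\emph{Step 1: the functions $g_{s,t}$ with $\lev(t)<j$ are $\eta_{j-1}$-transverse.} Let $J$ be a non-empty set of such indices, and let $x\in D_s$ satisfy $|g_{s,t}(x)|<\eta_{j-1}$ for all $t\in J$. We must show that
\[
\Bigl|\bigwedge_{t\in J}\frac{df_t}{R(t)}\Bigr|_x\ge\eta_{j-1}.
\]
If $J=\{\infty\}$ this is Proposition \ref{prop-cusp}(2). Otherwise let $t_0\in J$ have maximal level. Each centre $t\in J$ has $|f_t(x)|\le R(t)^2$, so $x\in D_t$. Hence $J\subset\cN(t_0)$. Since $R(s)\le R(t_0)$, we have $|g_{t_0,t}(x)|<\eta_{j-1}$ for $t\in J$. The inequality is now the induction hypothesis at $t_0$.

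\emph{Step 2: random weights are likely to work at $s$.} Choose the weights of the orbits of level $j$ independently and uniformly. We claim that the probability that one of the two families at $s$ is not $\zeta$-transverse tends to $0$ with $\zeta$, uniformly in all the data.

There are boundedly many subfamilies, so it suffices to consider one. It has the form $(\phi,\psi-z)$. Here $\phi$ collects the functions with indices of smaller level, $\psi$ does not depend on the weights, and $z$ is a random constant vector. By Step 1 we may assume that $\psi$ has at least one component. For the family $g$, the coordinates of $z$ are among the numbers $w_tR(t)/R(s)$. For the family $h$, they are among $-w_s$ and the numbers $w_tR(t)^2/R(s)^2-w_s$, $t\neq s$. By Lemma \ref{lem-nbr} the weights involved are independent and the ratios are bounded above and below. So $z$ has density at most $C$.

It remains to bound the Lebesgue measure of the set $Z$ of those $z$ for which the defining implication fails for $(\phi,\psi-z)$. Suppose that along a sequence of such data, with $\zeta\to0$, this measure stays bounded below. In the chart, $\psi$ is bounded, and $\phi,\psi$ have bounded derivatives of every positive order. The map $\phi$ is bounded too, since $Z\ne\emptyset$. After passing to a subsequence, the numbers of components are constant and $\phi,\psi$ converge smoothly to maps $\phi_*,\psi_*$.

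By Step 1, $\phi_*$ is a submersion at its zeros in $\{|u|\le\kappa\}$. Let $Z_*$ be the set of values of $\psi_*$ at those zeros where $(\phi_*,\psi_*)$ is not a submersion. It is compact. It has measure zero, by Sard's theorem for the restriction of $\psi_*$ to $\{\phi_*=0\}$. By compactness of the ball, every neighbourhood of $Z_*$ eventually contains $Z$. This contradiction proves the claim.

\emph{Step 3: a simultaneous choice.} There is one bad event for each of the finitely many orbits of centres $s$ of level $j$. It depends only on the weights of the elements of $\cN(s)$ of level $j$. Among centres of equal level the relation $t\in\cN(s)$ is symmetric. So each event shares variables with at most $C_1$ others, where $C_1\geq1$ depends only on $X$. By Step 2 we can choose $\eta_j\le\eta_{j-1}$, depending only on $X$, so that each event has probability at most $1/(e(C_1+1))$. The Lov\'asz local lemma \cite[Corollary 5.1.2]{AS} then says that with positive probability none of them occurs.
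\end{proof}

\subsection{The cells}
Fix weights as in Lemma \ref{lem-gp} and put
\[
V_s=\{x\in D_s:h_{s,t}(x)\ge0\text{ for all }t\in\cN(s)\}.
\]
For $t\ne s$, let $\ell_{s,t}$ be the Taylor polynomial of degree one of $h_{s,t}$ at $u=0$. Let $\ell_{s,s}=h_{s,s}$. These functions are $\Gamma_s$-invariant. The set $P_s=\{u:\ell_{s,t}(u)\ge0\text{ for all }t\}$ is an intersection of a round ball with half-spaces, possibly empty.

\begin{lemma}\label{lem-convex}
If $\lambda$ is small enough in terms of $X$, there is a $\Gamma_s$-equivariant homeomorphism $V_s\to P_s$ taking the zero set of each $h_{s,t}$ onto that of $\ell_{s,t}$. The functions $\ell_{s,t}$ which vanish at a given point of $P_s$ have independent differentials there.
\end{lemma}

\begin{proof}
Put $H_t(u,\tau)=(1-\tau)h_{s,t}(u)+\tau\ell_{s,t}(u)$ for $|u|<\kappa$ and $\tau\in[0,1]$. By \eqref{eq-flat}, $H_t(\cdot,\tau)$ is within $C\lambda$ of $h_{s,t}$ in the $C^1$ norm. Since $\eta$ does not depend on $\lambda$, we can take $\lambda$ so small that, at every point $(u,\tau)$, the functions $H_t$ which vanish have independent differentials in $u$.

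Near each point there is then a vector field which projects to $\partial_\tau$ and is tangent to every hypersurface $\{H_t=0\}$. Glue these fields by a partition of unity and average over $\Gamma_s$. The resulting flow preserves the compact condition $|u|^2\le w_s$, so on this set it runs from $\tau=0$ to $\tau=1$. It preserves the sign of each $H_t$, and gives the required map.
\end{proof}

We now fix such a $\lambda$, and allow $C,c$ to depend on it.

\begin{proof}[Proof of Proposition \ref{prop-tri}]
Let $x\in X_0$. By \eqref{eq-cover} some centre has $f_s(x)<0$. Let $j(x)$ be the least level of such a centre. The \emph{label} $L(x)$ is the set consisting of
\begin{itemize}
\item the centres $s$ which minimise $f_s(x)$ among those of level $j(x)$;
\item the indices $t$ of level less than $j(x)$, possibly $\infty$, with $f_t(x)=0$.
\end{itemize}
A centre $s$ belongs to $L(x)$ exactly when $f_s(x)\le0$, all indices $t$ of smaller level have $f_t(x)\ge0$, and all those of the same level have $f_t(x)\ge f_s(x)$. As $f_t>0$ outside $D_t$, this says that $x\in V_s$. For such $x$, an index $t\ne s$ of level at most $\lev(s)$ belongs to $L(x)$ if and only if $t\in\cN(s)$ and $h_{s,t}(x)=0$. The label contains an index of level greater than $\lev(s)$ if and only if $h_{s,s}(x)=0$.

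Let $L$ be the label of some point, and let $s\in L$ have maximal level. Then $L\subset\cN(s)$, and
\[
E(L):=\{x:L\subset L(x)\}=\{x\in V_s:h_{s,t}(x)=0\text{ for }t\in L\setminus\{s\}\}.
\]
A point of $E(L)$ has label exactly $L$ when none of the other functions $h_{s,t}$, including $h_{s,s}$, vanishes at it. By Lemma \ref{lem-convex}, $E(L)$ is $\Gamma_s$-equivariantly homeomorphic to a compact convex set of dimension $n+1-|L|$. Its relative interior corresponds to the points of label $L$, and its boundary to the union of the $E(L')$ with $L'\supsetneq L$. So the sets $E(L)$ are the closed cells of a locally finite, $\Gamma$-invariant, regular cell decomposition of $X_0$.

The stabiliser of $E(L)$ is $\Gamma_s$. Indeed, by Lemma \ref{lem-nbr} this group fixes every member of $L$, and no other member lies in the orbit of $s$. It fixes the centroid of the convex model, so $E(L)$ is equivariantly the cone on its boundary. Choose one cell in each orbit, cone in order of increasing dimension, and translate by $\Gamma$. We obtain an invariant triangulation of $X_0$ whose simplices are the chains of labels. No two vertices of a simplex lie in the same orbit, since their labels have different sizes.

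Let $\widetilde T$ be the barycentric subdivision of this triangulation. Its quotient is a simplicial complex \cite[III.1]{Bredon}. An element preserving a simplex fixes it pointwise, so the quotient triangulation is compatible. The type of a vertex is the dimension of the simplex of which it is the barycentre. Each cell lies in some $D_s$, and so has diameter at most $1/500$. This proves (1).

A simplex of $\widetilde T$ is a flag of chains of labels. Assign to it a centre $t$ of maximal level in the largest label that occurs. All its labels are subsets of $\cN(t)$, so each centre is assigned to at most $C$ simplices. The simplex lies in a closed cell which meets $D_t$.

If the simplex meets $B(x,1)$, then $d(x,t)\le2$. Lemma \ref{lem-scale}, applied at $t$ with $\rho=1$, gives $R(t)\ge cN_5(x)^{-(n+1)}$. Packing the centres of each level in the ball of radius $2$ about $x$ proves (2).

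Finally, a vertex $v$ of $\widetilde T$ is a chain of labels. Let $s$ be the centre assigned to it. The group $\Gamma_s$ is the stabiliser of the largest label and fixes all its members, so $\Gamma_v=\Gamma_s$. If $t$ is assigned to a simplex containing $v$, then $s\in\cN(t)$. Hence $d(s,t)\le3\kappa R(s)\le r(s)/8$. Apply Lemma \ref{lem-scale} with $x=s$ and $\rho=r(s)$, for which $N=|\Gamma_s|$. It gives $R(t)\ge c\,r(s)|\Gamma_s|^{-(n+1)}$. Packing in $B(s,r(s))$ proves (3).
\end{proof}

\section{Homotopy type}

\subsection{Reducing the degrees}
Berdnikov \cite[Theorem 3.1]{Berdnikov} showed that the degrees of a complex can be made bounded, within its homotopy type, at the cost of a polylogarithmic factor in its size; see also \cite[Section 3.2]{HLL}. That would lose linearity. We need instead a procedure whose cost may be polynomial but is local.

A \emph{$b$-colouring} of a simplicial complex assigns a colour to each vertex, so that adjacent vertices have different colours and each colour is adjacent to at most $b$ others. Two colours are adjacent if they occur at the ends of an edge.

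\begin{lemma}\label{lem-sparse}
Let $K$ be a finite simplicial complex with a $b$-colouring $\pi$, and let $W_i$ be the set of vertices of colour $i$. Then $K$ is homotopy equivalent to a simplicial complex with at most $C_b\sum_i|W_i|^{b+1}$ simplices, in which every vertex lies in at most $C_b$ simplices. The constant $C_b$ depends only on $b$.
\end{lemma}

We use Quillen's fibre lemma \cite[Propositions 1.6 and 7.6]{Quillen}, identifying posets with their order complexes. Let $p\colon Q\to P$ be order-preserving. If all the fibres $p^{-1}(P_{\le\sigma})$ are contractible, then $p$ is a homotopy equivalence. If they are all $j$-connected and $P$ is $j$-connected, then so is $Q$. The same holds with $P_{\ge\sigma}$ in place of $P_{\le\sigma}$.

\begin{proof}
For each colour $i$ in use, arrange $W_i$ along a path and choose a base point $*_i\in W_i$. Let $J_i$ be the poset of vertices and edges of this path. It is contractible and has fewer than $2|W_i|$ elements. Each of them is comparable to at most three elements, itself included.

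For a simplex $\sigma$ of $K$, let $I(\sigma)$ be the set of colours equal or adjacent to every colour of $\sigma$. This set depends only on $\pi(\sigma)$, contains $\pi(\sigma)$, and has at most $b+1$ elements. Put
\[
Q_\sigma=\Bigl\{z\in\prod_iJ_i:\ z_{\pi(v)}=v\text{ for }v\in\sigma,\quad z_i=*_i\text{ for }i\notin I(\sigma)\Bigr\}.
\]
This is a product of contractible posets. If $\sigma\subset\sigma'$ then $I(\sigma')\subset I(\sigma)$, so $Q_{\sigma'}\subset Q_\sigma$.

Let $Q$ be the set of pairs $(\sigma,z)$ with $z\in Q_\sigma$, with the product order, and project it to the poset of simplices of $K$. The fibre $\{(\sigma',z):\sigma'\supset\sigma\}$ retracts onto $\{\sigma\}\times Q_\sigma$ by $(\sigma',z)\mapsto(\sigma,z)$. This map is order-preserving and lies below the identity, so it is homotopic to the identity. The fibres are thus contractible, and $Q\simeq K$.

An element $(\sigma,z)$ is determined by $\pi(\sigma)$ and $z$. If $(\sigma',z')$ is comparable to it, then $\pi(\sigma')\subset I(\sigma)$. Given $\pi(\sigma')$, there are at most $3^{b+1}$ possibilities for $z'$. So each element is comparable to at most $6^{b+1}$ elements, and the order complex of $Q$ has degrees bounded in terms of $b$.

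Given $\pi(\sigma)$, there are at most $(2|W_i|)^{b+1}$ choices of $z$, where $i\in I(\sigma)$ maximises $|W_i|$. Each colour $i$ arises in this way from at most $2^{b+1}$ sets $\pi(\sigma)$. Hence $|Q|\le4^{b+1}\sum_i|W_i|^{b+1}$.
\end{proof}

\subsection{Proof of Theorems \ref{thm-hom} and \ref{thm-tors}}
Let $\widetilde T$ and $T$ be given by Proposition \ref{prop-tri}, and let $\cA$ be the set in \eqref{eq-sum}. For each vertex $v$ of $T$ choose $a(v)\in\cA$ and a lift $\tilde v\in B(a(v),1)$.

\begin{proof}[Proof of Theorem \ref{thm-hom}(1)]
Colour $v$ by $\pi(v)=(a(v),\operatorname{type}(v))$. If $v,v'$ are adjacent, the images of $a(v)$ and $a(v')$ in $M$ are at distance at most $3$. By packing, $\pi$ is a $b$-colouring with $b$ depending only on $X$. By Proposition \ref{prop-tri}(2), a colour with first entry $a$ is used at most $CN_5(a)^{n(n+1)}$ times. Since $T\simeq M$, the result follows from Lemma \ref{lem-sparse} and \eqref{eq-sum} with $p=n(n+1)(b+1)$.
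\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-hom}(2)]
We make the action free by a local form of Milnor's join construction. Let $E$ be the simplicial complex whose vertices are the triples $(\gamma,v,i)$, where $\gamma\in\Gamma$, $v$ is a vertex of $T$ and $0\le i\le j+1$. A set of triples is a simplex if the pairs $(v,i)$ are distinct and the points $\gamma\tilde v$ are vertices of a common simplex of $\widetilde T$.

Consider the simplicial map $E\to\widetilde T$ sending $(\gamma,v,i)$ to $\gamma\tilde v$. The preimage of a closed simplex $\sigma$ is a join of non-empty finite sets, one for each vertex of $\sigma$ and each $i$. There are at least $j+2$ factors, so this preimage is $j$-connected. As $X_0$ is contractible, $E$ is $j$-connected by the fibre lemma.

The group $\Gamma$ acts on the first coordinate. It acts freely on vertices, and no two vertices of a simplex lie in the same orbit. So it acts freely on $E$, and the quotient of the barycentric subdivision of $E$ is a finite simplicial complex $T_j$. It has fundamental group $\Gamma$ and $j$-connected universal cover.

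A vertex of $T_j$ is an orbit of simplices of $E$. Colour it by the set of pairs $(\pi(v),i)$ of its triples. This set has as many elements as the simplex has vertices, so adjacent vertices of $T_j$ get different colours. Adjacent colours are nested, and the first entries within a colour are pairwise equal or adjacent. Hence this is a $b'$-colouring, with $b'$ depending only on $X$ and $j$.

Fix a colour and one of its pairs, and let $a\in\cA$ be the point occurring in that pair. An orbit of this colour has a representative in which the corresponding triple has $\gamma=1$. Its image in $\widetilde T$ then meets $B(a,1)$, which leaves at most $CN_5(a)^{n(n+1)}$ possibilities for the image. The vertices of the image have stabilisers of order at most $N_5(a)$. Given the image and the colour, each of the at most $(n+1)(j+2)$ triples can therefore be chosen in at most $N_5(a)$ ways.

So the colour is used at most $CN_5(a)^{(n+1)(n+j+2)}$ times. The number of colours in which a given $a$ occurs is bounded in terms of $X$ and $j$. Lemma \ref{lem-sparse} and \eqref{eq-sum} now provide $K_j\simeq T_j$.
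\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-tors}]
We have $H_i(\Gamma)=H_i(K_j)$ for $j\ge\max(i,1)$, with any constant coefficients. So both homologies are those of simplicial complexes with $q\le C(X,i)\vol(M)$ simplices. The Betti numbers of such a complex are at most $q$. The order of the torsion subgroup of $H_i$ is the greatest common divisor of the non-zero minors of largest size of the boundary matrix $\partial_{i+1}$. Its columns have norm $\sqrt{i+2}$, so Hadamard's inequality gives Gabber's bound
\begin{equation}\label{eq-gabber}
\log|(H_i)_{\rm tors}|\le\tfrac q2\log(i+2).
\end{equation}
The theorem follows.
\end{proof}

\subsection{Lower bounds}
We finish with the sharpness statements announced after Theorem \ref{thm-tri}. The second one also shows that the bounded degree triangulations of \cite[Theorem 2]{AB} have no analogue in dimension at least $4$.

\begin{proposition}\label{prop-sharp}
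\leavevmode
\begin{enumerate}
\item If $\Gamma$ is uniform, every $\Gamma$-invariant triangulation of $X$ has at least $c\vol(M)$ orbits of $n$-simplices.
\item For every $n\ge4$ and every prime $p\ge5$, there is a closed arithmetic hyperbolic $n$-orbifold such that every triangulation of its underlying space has a vertex lying in at least $c\log p$ simplices.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $q$ be the number of orbits, and let $\Gamma'\subset\Gamma\cap G^\circ$ be torsion-free of finite index. Barycentric subdivision gives a fundamental cycle of $\Gamma'\bs X$ with at most $(n+1)!\,[\Gamma:\Gamma']q$ simplices. The simplicial volume of this manifold equals $c\,[\Gamma:\Gamma']\vol(M)$ by the Gromov--Thurston proportionality principle, and $c>0$ by \cite{LS,Bucher}.

(2) Let $\zeta=e^{2\pi i/p}$, $F=\QQ(\zeta)$ and $k=F\cap\RR$. Choose $\xi\in k$ positive at the identity embedding and negative at all the others. On the $k$-vector space $F^2\oplus k^{n-3}$ consider the quadratic form
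\[
z_1\bar z_1+z_2\bar z_2+t_1^2+\dots+t_{n-4}^2-\xi t_0^2.
\]
It has signature $(n,1)$ at one place and is definite at the others, and $k\ne\QQ$. So the stabiliser of $\mathcal O_F^2\oplus\mathcal O_k^{n-3}$ is a uniform arithmetic lattice in $\mathrm{SO}(n,1)^\circ$. It contains the element $\gamma$ which multiplies $z_1,z_2$ by $\zeta$ and fixes the $t_i$. Take a torsion-free normal subgroup $\Gamma'$ of finite index and put $\Gamma=\Gamma'\langle\gamma\rangle$.

Finite subgroups of $\Gamma$ embed in $\Gamma/\Gamma'\cong\ZZ/p$. Near the image $x$ of a fixed point of $\gamma$, the space $M$ is therefore the product of $\RR^{n-4}$ with the cone on the lens space $L(p,1)$. It follows that $H_{n-2}(M,M\setminus\{x\};\ZZ)\cong\ZZ/p$. In any triangulation this group is a reduced homology group of the link of the simplex whose interior contains $x$. By \eqref{eq-gabber}, that link has at least $c\log p$ simplices.
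\end{proof}

\end{document}
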